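\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsfonts,amssymb}

\newcommand{\tr}{\mathrm{tr}}
\newcommand{\rk}{\mathrm{rank}}
\newcommand{\dist}{\mathrm{dist}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}

\title{Number-on-forehead communication has no XOR lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Fix $k\ge4$ and consider $k$ parties, each with $n$ bits on the forehead. We give a polynomial-time computable partial function $f:(\{0,1\}^n)^k\to\{-1,1\}$ with the following properties.
\begin{itemize}
\item[(i)] Without prior entanglement, computing $f$ with error $1/3$ takes communication $\Omega(n/\log n)$, even with shared randomness and quantum messages.
\item[(ii)] For every $\ell$, the product of $\ell$ copies of $f$ can be computed deterministically with $O(n)$ bits, a bound independent of $\ell$.
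\item[(iii)] With prior entanglement, $f$ can be computed without error with $24$ classical bits.
\end{itemize}
A non-explicit variant has the optimal $\Omega(n)$ in (i). Thus the model obeys no XOR lemma, and its discrepancy bound fails for entangled parties.
\end{abstract}

\bigskip

An \emph{XOR lemma} says that the parity of many instances of a hard function is much harder than a single instance. For two-party communication this is true of every function. Once one instance costs more than a constant, the cost of $\ell$ instances grows at least like $\sqrt\ell$, up to logarithmic factors \cite{BBCR13,IR24}. Moreover, small discrepancy decays exponentially in $\ell$, whatever the input distribution \cite{LSS08}.

We consider the \emph{number-on-forehead} model \cite{CFL83}, where the input is $x=(x_1,\ldots,x_k)$ and party $i$ sees everything except $x_i$. Viola and Wigderson \cite{VW08} prove an XOR lemma for discrepancy under the uniform distribution, and Sherstov \cite{She16} proves one for set disjointness. To our knowledge it has remained open, for each fixed $k\ge3$, whether an XOR lemma holds for all functions, either for randomized communication or for discrepancy. We answer no for every $k\ge4$. The closest precursor is Mermin's three-party game, whose bias does not decay when copies are XORed (see \cite{BBB19}). That game has constant communication complexity, so it says nothing about hard functions.

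The same example settles a second question. Between two parties discrepancy is a lower bound even in the presence of entanglement \cite{LS09,SZ08}. In the number-on-forehead model, Lee, Schechtman and Shraibman \cite{LSS09} extend the discrepancy bound to quantum messages, and Bri\"et, Buhrman, Lee and Vidick \cite{BBLV13} extend it to certain shared states. Statement (iii) shows that it cannot be extended to all states. For the related questions with numbers in hand see \cite{BV13,BBB19}. Recently Wang, Wu and Yang \cite{WWY26} obtained an exponential quantum advantage with numbers on the forehead. Our gap is constant versus linear, but their result needs only three parties and no prior entanglement.

The promise on the input is not essential: it can be tested with error $\delta$ using $O(\log1/\delta)$ bits. So the total function that equals $1$ off the promise still satisfies (i), has a bounded-error entangled protocol with $O(1)$ bits, and has a randomized protocol with $O(n+\ell\log\ell)$ bits for the product of $\ell$ copies. In the non-explicit variant, $n/\log n$ copies of a total function thus cost the same as one, up to a constant factor. If $k$ is allowed to grow, the proof gives $\Omega(n/(2^k\log n))-O(1)$ in (i) and $O(n/2^k)$ in (ii). We do not settle $k=3$, where perfect entangled strategies for XOR games are known to give only a bounded advantage \cite{BH20}.

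One step of our argument parallels the proof by Derksen and Viola \cite{DV23} that interleaved products mix. They regroup the indices in the trace of an interleaved product, so that it becomes a Fourier coefficient at a tensor product of representations, and then apply Cauchy--Schwarz and Parseval. Here such a trace appears when we square the correlation of a protocol with $f$. We carry out their regrouping for a Heisenberg group $G$, and use the resulting bound on subgroups of $G^2$ as well as on $G^2$ itself.

Several other ideas are borrowed. Passing from large Fourier coefficients to a nearly commutative subgroup follows the inverse theorem for the $U^3$ norm \cite{Gow98,Sam07} and its use in stabilizer testing \cite{AD25,ABD24,BDH25,MT24}. The reduction from foreheads to hands is the densification of Conlon, Fox and Zhao \cite{CFZ15}. The algebraic obstruction is a robust form of one behind the failure of the Birkhoff--Witt theorem over some rings (cf.~\cite{Hig69}): an alternating form on a module need not be the antisymmetrization of a bilinear form.

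\paragraph{Definition of the function.}

Write $e(z)=\exp(2\pi\mathrm{i}z)$. Let $n$ be large and let $m=2^t$ be the largest power of two that is at most $n/(300\cdot2^k)$. A matrix over $\F_2$ is \emph{alternating} if it is symmetric with zero diagonal. The construction depends on five alternating $m\times m$ matrices $Y_0,\ldots,Y_4$, and the lower bound will be $\Omega(r)-O(1)$, where
\[
r=\min_{C\in\F_2^{m\times m}}\ \max_j\ \rk(Y_j+Y_jC+C^TY_j).
\]
At the end of the paper we give explicit matrices with $r\ge m/(17t)-3$, and show that random ones have $r\ge m/25$.

Let $\theta=X^2+X+1$ and $R=\Z[X]/(2,\theta)^5$. Each element of $R$ is uniquely a sum $\sum_{j=0}^4(a_j+b_jX)\theta^j$ with $a_j,b_j\in\Z/2^{5-j}$. Let $\lambda_j$ send this element to $a_j/2^{5-j}\in\mathbb{R}/\Z$. We have $|R|=2^{30}$ and $32R=0$, and $1,X,\ldots,X^9$ generate $R$ additively. Since $2$ and $\theta$ are nilpotent and $X(X+1)=\theta-1$, both $X$ and $X-1$ are units.

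For $u,v\in R^m$ set
\[
\omega(u,v)=\sum_{j=0}^4\ \sum_{a<b:\ Y_j(a,b)=1}\lambda_j(u_av_b-u_bv_a).
\]
This is additive in each argument, and for all $\alpha\in R$
\begin{equation}\label{eq:form}
\omega(\alpha u,v)=\omega(u,\alpha v),\qquad \omega(\alpha u,u)=0.
\end{equation}
The elements $\mu_j=2^{4-j}\theta^j$ are annihilated by $2$ and by $\theta$. Hence for $u\in\Z^m$ and $w\in R^m$
\begin{equation}\label{eq:socle}
\omega(\mu_ju,w)=\tfrac12\,u^TY_jw^0,
\end{equation}
where $w^0\in\F_2^m$ lists the coefficients $a_0$ of the entries of $w$, modulo $2$. Let $V$ be the quotient of $R^m$ by the submodule $\{u:\omega(u,\cdot)=0\}$, so that $\omega$ is non-degenerate on $V$. Put $N=|V|\le2^{30m}$ and $d=\sqrt N$.

Define
\[
S=\{(a,\ a+y,\ a+Xy,\ y):a,y\in V\}\le V^4,\qquad
(\alpha_1,\alpha_2,\alpha_3,\alpha_4)=(X-1,\ -X,\ 1,\ X-X^2).
\]
The $\alpha_i$ are units, so each $\omega_i(u,v)=\omega(\alpha_iu,v)$ is alternating and non-degenerate. Expanding by \eqref{eq:form} gives $\sum_i\omega_i(s_i,s_i')=0$ for all $s,s'\in S$.

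A symplectic basis for $\omega_i$ yields the usual shift-and-phase matrices $W_i(v)$, $v\in V$. They are $d\times d$ monomial matrices whose non-zero entries are $32$nd roots of unity, with $W_i(0)=I$ and
\begin{equation}\label{eq:weyl}
W_i(u)W_i(v)=e(\gamma_i(u,v))\,W_i(u+v),\qquad \tr\,W_i(v)=0\ \text{ for }v\ne0.
\end{equation}
Here $\gamma_i$ is biadditive and $\gamma_i(u,v)-\gamma_i(v,u)=\omega_i(u,v)$. Note that $W_i(v)^{32}=\pm I$. The matrices $e(z/64)W_i(v)$ with $z\in\Z/64$ form a Heisenberg group $G_i$ of order $64N$.

For $s\in V^4$ let $W(s)=W_1(s_1)\otimes\cdots\otimes W_4(s_4)$. The form $\gamma(s,s')=\sum_i\gamma_i(s_i,s_i')$ is symmetric on $S$, so the $W(s)$ with $s\in S$ commute. Write $S$ as a direct sum of cyclic groups, and rescale $W$ at each generator so that its order divides that of the generator. This gives $64$th roots of unity $\tau(s)$ such that $s\mapsto\overline{\tau(s)}W(s)$ is a representation of $S$. Equivalently,
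\begin{equation}\label{eq:tau}
\tau(s)\tau(s')=e(\gamma(s,s'))\,\tau(s+s')\qquad(s,s'\in S).
\end{equation}
The average of this representation is a projection of trace $d^4/|S|=1$. So there is a unit vector $\psi$ with
\begin{equation}\label{eq:psi}
\psi\psi^*=\E_{s\in S}\,\overline{\tau(s)}\,W(s).
\end{equation}
Extend $\tau$ by zero outside $S$. Then \eqref{eq:weyl} and \eqref{eq:psi} give $\psi^*W(s)\psi=\tau(s)$ for every $s\in V^4$.

Now view $x_1,\ldots,x_k$ as elements of the field $\F_{2^n}$. For $i\le4$, party $i$ computes $\prod_{j\ne i}x_j$. She reads its first $\log_2N$ bits as an element $v_i\in V$, reads the next six as an element $z_i\in\Z/64$, and forms $g_i=e(z_i/64)W_i(v_i)\in G_i$. The promise is that
\[
(g_1\otimes g_2\otimes g_3\otimes g_4)\,\psi=\pm\psi,
\]
and $f(x)$ is the sign. In other words, with $v=(v_1,\ldots,v_4)$ and $z=\sum_iz_i$, the promise is that $\tau(v)e(z/64)=\pm1$, and $f(x)$ is this number. The bases above can be found by Gaussian elimination modulo $32$, and $\tau$ can be evaluated by \eqref{eq:tau}. So $f$ is computable in polynomial time.

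\paragraph{Proof of (i), (ii) and (iii).}

For (ii), each of the first four parties multiplies her $\ell$ elements of $G_i$ in the order of the copies, and announces the result with at most $30m+6$ bits. The tensor product of the four results multiplies $\psi$ by the product of the $\ell$ signs.

For (iii), these parties share $\psi$. Party $i$ measures the unitary $g_i$ and announces the outcome, which is a $64$th root of unity. The four outcomes multiply to $f(x)$.

We also justify the test of the promise. A random character of $V^4$ that is trivial on $S$ is a product of four functions of one $v_i$ each, and it detects $v\notin S$ with probability at least $1/2$. By \eqref{eq:tau} the map $s\mapsto\tau(s)^2e(\gamma(s,s))$ is a character of $S$, and so it extends to a character of $V^4$. Hence, when $v\in S$, the square of $\tau(v)e(z/64)$ is a product of four $32$nd roots of unity, each known to one party.

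It remains to prove (i). Call $f_1,\ldots,f_k$ \emph{cylindrical} if they are complex functions of $x$ bounded by $1$ and $f_i$ does not depend on $x_i$. Everything rests on the following bound, for all cylindrical functions and all odd $q\ge1$:
\begin{equation}\label{eq:main}
N^2\,\bigl|\E_x\,\tau(v)^qf_1(x)\cdots f_k(x)\bigr|\le O(1)\cdot2^{-\Omega(r)}.
\end{equation}

We first deduce (i) from it. Let $\chi$ be a non-trivial additive character of $\F_{2^n}$ and let $i\le 4$. Apply Cauchy--Schwarz once in each variable $x_j$ with $j\ne i$, as in \cite{BNS92,VW08}. For cylindrical functions this gives
\begin{equation}\label{eq:bns}
\Bigl|\E_x\,\chi\Bigl(\prod_{j\ne i}x_j\Bigr)\prod_{j\ne i}f_j(x)\Bigr|
\le\Bigl(\E_{x,x'}\,\chi\Bigl(\prod_{j\ne i}(x_j+x_j')\Bigr)\Bigr)^{1/2^{k-1}}
\le(k2^{-n})^{1/2^{k-1}}\le\epsilon,
\end{equation}
where $\epsilon=2^{-300m}$. In particular every non-trivial parity of the bits describing $(v_i,z_i)_{i\le4}$ has bias at most $\epsilon$. So a uniform $x$ satisfies the promise with probability at least $1/(32N^2)-(64N)^4\epsilon\ge1/(64N^2)$.

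Set $f=0$ off the promise. Then $f$ is the average of $\tau(v)^qe(qz/64)$ over odd $q<64$. The factor $e(qz_i/64)$ can be absorbed into $f_i$, so \eqref{eq:main} also holds with $f$ in place of $\tau(v)^q$.

Consider a protocol that sends $c$ qubits and has no prior entanglement, and fix its shared randomness. Expand each transmitted qubit in the standard basis. This writes the final state as a sum of $2^c$ product vectors, whose $i$th factors have norm at most $1$ and do not depend on $x_i$ (cf.~\cite{LSS09}). So the expected $\pm1$ output is a sum of at most $4^c$ products of cylindrical functions. The same holds for classical protocols, by summing over transcripts. If the error is at most $1/3$, then averaging over the shared randomness gives $1/192\le4^c\cdot O(1)\cdot2^{-\Omega(r)}$, which is (i).

\paragraph{From foreheads to hands.}

We turn to Inequality \eqref{eq:main}. Raising the entries of the $W_i$ to the power $q$ is a Galois conjugation. It replaces $\omega,\gamma_i,\tau$ with $q\omega,q\gamma_i,\tau^q$, and it preserves non-degeneracy and \eqref{eq:form}--\eqref{eq:tau}. Since we use nothing else, we may take $q=1$.

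We reduce to the following inequality, for all $h_1,\ldots,h_4:V\to\C$ bounded by $1$:
\begin{equation}\label{eq:hands}
\bigl|\E_{s\in S}\,\tau(s)h_1(s_1)h_2(s_2)h_3(s_3)h_4(s_4)\bigr|\le O(1)\cdot2^{-\Omega(r)}.
\end{equation}

For $i\le4$ and $a\in V$, let $\nu_{i,a}(x)$ be $N$ if $v_i=a$ and $0$ otherwise. The function $\nu_{i,a}-1$ is a signed sum of $N-1$ non-trivial characters of $\prod_{j\ne i}x_j$. By \eqref{eq:bns}, all cylindrical functions satisfy
\begin{equation}\label{eq:nu}
\Bigl|\E_x\,(\nu_{i,a}-1)\prod_{j\ne i}f_j\Bigr|\le N\epsilon.
\end{equation}
Given functions $H_{i,a}$ that do not depend on $x_i$, put
\[
\Lambda=\E_x\,\E_{s\in S}\,\tau(s)\prod_{i\le4}H_{i,s_i}(x)\prod_{j>4}f_j(x).
\]
Initially $H_{i,a}=\nu_{i,a}f_i$, and then $|\Lambda|$ is the left-hand side of \eqref{eq:main}. For $i=1,2,3,4$ in turn we replace the $H_{i,a}$ with functions bounded by $1$.

At step $i$ define
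\[
D_a=\E_{x_i}\,\E_{s\in S:\,s_i=a}\,\tau(s)\prod_{j\le4,\ j\ne i}H_{j,s_j}\prod_{j>4}f_j .
\]
This does not depend on $x_i$, and $|D_a|\le N^3$. Since $s_i$ is uniform in $V$ we have $\Lambda=\E_{a,x}\,\nu_{i,a}f_iD_a$. Therefore
\[
|\Lambda|^2\le\E_{a,x}\,\nu_{i,a}|D_a|^2\le\E_{a,x}|D_a|^2+N^7\epsilon\le\E_{a,x}|D_a|+4N^7\epsilon.
\]
The first inequality is Cauchy--Schwarz, using $\E_a\nu_{i,a}=1$. For the second, expand the square and fix both copies of $s$ and of $x_i$. What remains is $N^6$ times a product as in \eqref{eq:nu}. For the third, bound one factor $|D_a|$ by $\E_{x_i}\E_{s:\,s_i=a}\prod_{i<j\le4}\nu_{j,s_j}$. Then replace these $\nu_{j,s_j}$ with $1$, one at a time. By \eqref{eq:nu} each replacement costs at most $N^6\epsilon$.

Let the new $H_{i,a}$ be the conjugate of the phase of $D_a$, so that the new $\Lambda$ is $\E_{a,x}|D_a|$. After four steps all the functions are bounded by $1$, and \eqref{eq:hands} applies for each fixed $x$. As $N^7\epsilon\le2^{-m}\le2^{-r}$, taking four square roots gives \eqref{eq:main}.

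\paragraph{Interleaved traces.}

We now prove Inequality \eqref{eq:hands}. Let $\beta>0$ be its left-hand side and let $\eta=\beta^2/4$. Say that a submodule $U\le V$ \emph{splits} if there is a biadditive $B:U\times U\to\mathbb{R}/\Z$ such that, for all $u,u'\in U$ and $\alpha\in R$,
\begin{equation}\label{eq:split}
B(\alpha u,u')=B(u,\alpha u'),\qquad B(u,u')-B(u',u)=\omega(u,u').
\end{equation}
Here we show that some submodule of index $\eta^{-O(1)}$ splits. Afterwards we show that a submodule that splits has index at least $2^{r/2}$. Together these give \eqref{eq:hands}.

For $i\le3$ consider the Fourier coefficient $F_i=\frac1d\sum_vh_i(v)W_i(v)$. By \eqref{eq:weyl} we have $\tr(F_i^*F_i)\le d$. For $(a,b)\in V^2$ define
\[
T_i(a,b)=\frac1d\bigl|\tr\bigl(F_i^*\,W_i(a)\,F_i\,W_i(b)^*\bigr)\bigr|.
\]
On $V^2$ we use the non-degenerate forms $\sigma_i((a,b),(a',b'))=\omega_i(a,a')-\omega_i(b,b')$. For a subgroup $L\le V^2$ write $L_i=\{p\in L:\sigma_i(p,L)=0\}$. We need three inequalities:
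\begin{align}
\sum_{p\in V^2}T_1(p)T_2(p)T_3(p)&\ge\beta^2N,\label{eq:triple}\\
\E_{p\in p_0+L}\,T_i(p)^2&\le[L:L_i]^{-1/2}\qquad\text{for all }L\le V^2\text{ and }p_0\in V^2,\label{eq:mix}\\
\sum_{a\in V}T_i(a,a-u)^2&\le1\qquad\text{for all }u\in V.\label{eq:diag}
\end{align}

For \eqref{eq:triple}, let $M_y=F_1\otimes F_2\otimes F_3\otimes W_4(y)$. Then $d\,\psi^*M_y\psi$ is the average of $\tau(s)h_1(s_1)h_2(s_2)h_3(s_3)$ over the $s\in S$ with $s_4=y$. By Cauchy--Schwarz,
\[
\beta^2\le N\,\E_y|\psi^*M_y\psi|^2=N\,\E_y\,\tr(M_y^*\,\psi\psi^*\,M_y\,\psi\psi^*).
\]
Substituting \eqref{eq:psi} and its adjoint turns the right-hand side into
\[
N\,\E_{s,s'\in S}\,\overline{\tau(s)}\tau(s')\prod_{i\le3}\tr\bigl(F_i^*W_i(s_i)F_iW_i(s_i')^*\bigr)\cdot\E_y\,\tr\bigl(W_4(y)^*W_4(s_4)W_4(y)W_4(s_4')^*\bigr).
\]
The last average is $d$ if $s_4=s_4'=0$, and $0$ otherwise. So only $s=(a,a,a,0)$ and $s'=(b,b,b,0)$ contribute, and the expression is at most $N\cdot N^{-4}d^4\sum_pT_1(p)T_2(p)T_3(p)$. This is \eqref{eq:triple}.

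For \eqref{eq:mix} we regroup as in \cite{DV23}, collecting the odd factors of the interleaved product in one tensor and the even factors in another. Dropping the subscript $i$,
\[
\tr\bigl(F^*W(a)FW(b)^*\bigr)=\sum_{j_1,j_2,j_3,j_4}\Bigl(\overline{F_{j_1j_4}}\,F_{j_2j_3}\Bigr)\Bigl(W(a)_{j_1j_2}\,\overline{W(b)_{j_4j_3}}\Bigr).
\]
That is, $T(p)=|\xi^*\pi(p)\xi|$, where $\pi(a,b)=W(a)\otimes\overline{W(b)}$ and $\xi\in\C^N$ lists the entries of $F/\sqrt d$. Since $\|\xi\|\le1$ we have $T\le1$.

The left-hand side of \eqref{eq:mix} is at most the largest eigenvalue of $\rho=\E_{p\in L}\,\pi(p)\xi\xi^*\pi(p)^*$. This matrix is positive semidefinite, has trace at most $1$, and commutes with $\pi(p)$ for $p\in L$. Restrict these $\pi(p)$ to its top eigenspace, of dimension $D$ say. Conjugation by $\pi(p')$ multiplies $\pi(p)$ by $e(\sigma_i(p',p))$, and different cosets $p+L_i$ give different characters of $p'\in L$. So the restrictions coming from different cosets are linearly independent, and $D^2\ge[L:L_i]$. The eigenvalue is at most $1/D$, which proves \eqref{eq:mix}. The case $L=V^2$ is the Parseval bound $\sum_pT_i(p)^2\le N$.

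For \eqref{eq:diag}, expanding $F_i$ and using \eqref{eq:weyl} gives
\[
T_i(a,a-u)=\bigl|\E_{w\in V}\,\overline{h_i(w+u)}\,h_i(w)\,e(\gamma_i(w,u))\,e(\omega_i(a,w))\bigr|.
\]
As $a$ varies these are the moduli of the Fourier coefficients of one function bounded by $1$, so Parseval applies.

With these inequalities in hand, let $A=\{p:T_2(p)\ge\eta\text{ and }T_3(p)\ge\eta\}$. By Cauchy--Schwarz, the terms of \eqref{eq:triple} with $T_2(p)<\eta$ add up to at most $\eta N$, and so do those with $T_3(p)<\eta$. Hence $|A|\ge\eta N$.

Take $\pi$ and $\xi$ for $i=3$. Choose scalars $c_p$ of modulus $1$ with $c_p\,\xi^*\pi(p)\xi=T_3(p)$, and let $M=\sum_{p\in A}c_p\pi(p)$. Since $\tr\,\pi(p)=0$ for $p\ne0$,
\[
(\eta|A|)^4\le\|M\|^4\le\tr(M^*MM^*M)\le N\cdot\bigl|\{(p_1,p_2,p_3,p_4)\in A^4:p_1+p_3=p_2+p_4\}\bigr|.
\]
Thus $A$ has at least $\eta^5|A|^3$ additive quadruples.

We use two known theorems. By the Balog--Szemer\'edi--Gowers theorem \cite{Gow98,TV06}, a set $A$ with $\delta|A|^3$ additive quadruples has a subset $A'$ with $|A'|\ge(\delta/2)^{O(1)}|A|$ and $|A'+A'|\le(2/\delta)^{O(1)}|A'|$. By Theorem 1.1 of Gowers, Green, Manners and Tao \cite{GGMT24}, if $|A'+A'|\le Q|A'|$ in an abelian group annihilated by $32$, then $A'$ is covered by $(2Q)^{O(1)}$ cosets of a subgroup of size at most $|A'|$. So there is a coset $p_0+L$ with
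\[
|L|\le|A|,\qquad|A\cap(p_0+L)|\ge\eta^{O(1)}|A|.
\]

In particular $|L|\ge\eta^{O(1)}N$, and $A$ has density at least $\eta^{O(1)}$ in $p_0+L$. By \eqref{eq:mix}, both $L_2$ and $L_3$ have index at most $\eta^{-O(1)}$ in $L$. By \eqref{eq:diag}, each coset of the diagonal $\Delta=\{(a,a):a\in V\}$ contains at most $\eta^{-2}$ elements of $A$. Hence $|L\cap\Delta|\le\eta^{-O(1)}$.

Let $K=L_2\cap L_3$, so that $|K|\ge\eta^{O(1)}N$. Recall that $\alpha_3=1$ and $\alpha_2=-X$. Thus $K+XK$ lies in the annihilator of $K$ under $\sigma_3$, which has size $N^2/|K|$. It follows that $[K+XK:K]\le\eta^{-O(1)}$.

Let $K^{(j)}=\{p:p,Xp,\ldots,X^jp\in K\}$. Then $K^{(j+1)}$ is the kernel of the map $p\mapsto X^{j+1}p$ from $K^{(j)}$ to $(K+XK)/K$. So $K^{(9)}$ has size at least $\eta^{O(1)}N$. It equals $\{p:Rp\subseteq K\}$, and so it is a submodule. By the bound on $|L\cap\Delta|$, the submodule
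\[
U=\{a-b:(a,b)\in K^{(9)}\}
\]
has index at most $\eta^{-O(1)}$ in $V$.

For $(a,a-u)$ and $(a',a'-u')$ in $K^{(9)}$, the vanishing of $\sigma_3$ reads
\[
\omega(a,u')-\omega(a',u)=\omega(u,u').
\]
The case $u=0$ shows that $B(u,u')=\omega(a,u')$ does not depend on the choice of $a$. This $B$ satisfies \eqref{eq:split}, so $U$ splits.

\paragraph{Large submodules do not split.}

Suppose that $U$ has index $2^\kappa$ and $B$ satisfies \eqref{eq:split}. We show that $r\le2\kappa$.

The vectors in $\Z^m$ whose image in $V$ lies in $U$ form a subgroup $\Gamma$ of index at most $2^\kappa$. Its reduction modulo $2$ is a subspace $\Gamma_2\le\F_2^m$ of codimension at most $\kappa$. For $u,v\in\Gamma$ the value $B(\mu_ju,v)=B(u,\mu_jv)$ depends only on $u$ and $v$ modulo $2$, because $2\mu_j=0$. So it equals $\frac12B_j(u,v)$ for a bilinear form $B_j:\Gamma_2\times\Gamma_2\to\F_2$.

If $u_0,\ldots,u_4\in\Gamma$ satisfy $\sum_jY_ju_j=0$ modulo $2$, then $\sum_j\mu_ju_j$ is zero in $V$ by \eqref{eq:socle}. Therefore
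\[
\Bigl(\sum_jY_ju_j,\ v\Bigr)\mapsto\sum_jB_j(u_j,v)
\]
is a well-defined bilinear form on $(\sum_jY_j\Gamma_2)\times\Gamma_2$. Extend it to $\F_2^m\times\F_2^m$ and let $C$ be its matrix. Then $B_j(u,v)=u^TY_jCv$ on $\Gamma_2$, with the same $C$ for all $j$.

By \eqref{eq:socle} and \eqref{eq:split}, for $u,v\in\Gamma$,
\[
\tfrac12\,u^TY_jv=\omega(\mu_ju,v)=B(\mu_ju,v)-B(\mu_jv,u)=\tfrac12\,u^T(Y_jC+C^TY_j)v.
\]
So each $Y_j+Y_jC+C^TY_j$ vanishes on $\Gamma_2\times\Gamma_2$, and has rank at most $2\kappa$. This completes the proof of \eqref{eq:hands}, and with it that of \eqref{eq:main}.

\paragraph{The five matrices.}

First let $Y_0,\ldots,Y_4$ be independent uniform alternating matrices. Fix $C$ and consider the linear map $Y\mapsto Y+YC+C^TY$ on alternating matrices. We bound the dimension of its kernel over the algebraic closure of $\F_2$. If $YC=(C+I)^TY$, then the generalized eigenspaces of $C$ for $\lambda$ and $\lambda'$ are orthogonal under $Y$ unless $\lambda'=\lambda+1$. Divide the field into two classes that separate each $\lambda$ from $\lambda+1$. This gives two complementary subspaces, and $Y$ vanishes on each. So the kernel has dimension at most $m^2/4$.

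An alternating matrix of rank at most $b$ is a sum of at most $b/2$ matrices $uv^T+vu^T$, so there are at most $2^{mb}$ of them. By a union bound over $C$, the probability that $r\le b$ is at most
\[
2^{m^2}\Bigl(2^{\,mb+m^2/4-m(m-1)/2}\Bigr)^5 .
\]
For $b=m/25$ this tends to zero, which gives the non-explicit variant.

For the explicit matrices, write $\F_2^m=(\F_2^2)^{\otimes t}$ with the factors indexed by $\Z/t$. Let $P_0=I$. Let $P_1$ and $P_2$ act on factor $0$ by $\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}0&1\\1&1\end{smallmatrix}\right)$. Let $P_3$ and $P_4$ permute the factors by $i\mapsto-i$ and $i\mapsto1-i$. All five are symmetric. Set $Y_j=P_j+\delta_j\delta_j^T$, where the vector $\delta_j$ is the diagonal of $P_j$.

Let $C$ attain the minimum in the definition of $r$, and let $b=r+3$. Each $P_j+P_jC+C^TP_j$ has rank at most $b$. In particular $\rk(I+C+C^T)\le b$. Adding $(I+C+C^T)P_j$ shows that $\rk(P_jC+CP_j)\le2b$.

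Let $G=SL(2,2)^t$ act on $\F_2^m$ factor by factor. Each element of $SL(2,2)$ is a product of at most two of the $2\times2$ matrices above, and $P_3P_4$ shifts the factors cyclically. So each $g\in G$ is a product of at most $4t$ matrices $P_j$, and $\rk(gC+Cg)\le8tb$.

For subspaces of $\F_2^m\oplus\F_2^m$ write $\dist(E,E')=2\dim(E+E')-\dim E-\dim E'$. The graph $E$ of $C$ satisfies $\dist(E,gE)\le16tb$ for all $g\in G$. Such a subspace is close to an invariant one (cf.~\cite{KP21}), and we include a proof. The function $\phi(E')=\E_g\,\dist(E',gE)$ is $G$-invariant and satisfies
\[
\phi(E'+E'')+\phi(E'\cap E'')\le\phi(E')+\phi(E'').
\]
Hence the sum $E_0$ of all its minimizers is a $G$-invariant minimizer, and $\dist(E_0,E)=\phi(E_0)\le\phi(E)\le16tb$.

The group $SL(2,2)$ spans all $2\times2$ matrices, so $G$ spans all $m\times m$ matrices. Thus $E_0=\F_2^m\otimes J$ for a subspace $J\le\F_2^2$. If $E_0$ is zero, the whole space, or $0\oplus\F_2^m$, then $m\le\dist(E_0,E)\le16tb$. Otherwise $E_0$ is the graph of a scalar $\lambda$, and $\rk(C+\lambda I)\le8tb$. Then $\rk(C+C^T)\le16tb$, and so $m=\rk(I)\le16tb+b$. In both cases $r\ge m/(17t)-3$.

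\end{document}
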